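# Entropic selection in Monge's problem for all marginals of finite entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study entropic optimal transport for the Euclidean distance on $\mathbb R^d$, $d\ge2$. We prove that the entropic plans converge to an explicit optimal plan whenever the marginals have finite entropy and a finite first moment. The supports may overlap or be unbounded, and the densities need no regularity. In the same generality we prove a sharp $O(\varepsilon)$ bound on the excess transport cost and a Gaussian local limit theorem, and we find the limit of the renormalized difference between the entropic and optimal costs. We also show that convergence can fail for singular marginals.

## 1. Introduction

For probability measures $\mu,\nu$ on $\mathbb R^d$ with finite first moments, let $\pi_\varepsilon$ be the minimizer of
$$
\mathrm{EOT}_\varepsilon=\min_{\pi\in\Pi(\mu,\nu)}\int|x-y|\,d\pi+\varepsilon H(\pi\mid\mu\otimes\nu).
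$$
At $\varepsilon=0$ this is Monge's problem, with value $W_1$, and it usually has many optimal plans. The *entropic selection problem*, raised by Léonard [9], asks whether $\pi_\varepsilon$ converges as $\varepsilon\to0$, and to which plan. The companion question, studied by Pal [15], is to find the difference between the entropic and optimal costs.

### Previous results

For strictly convex costs with regular potentials, Pal [15] found this difference up to $o(\varepsilon)$ by a Gaussian approximation of $\pi_\varepsilon$. Nenna, Pass, Pegon and Tocquec [12] obtained an expansion and a selection principle for nondegenerate costs with a regular contact set. The distance cost is neither smooth nor nondegenerate.

Selection is classical for finite supports [5]. For the distance on the line it was proved by Di Marino and Louet [6] under integrability conditions, and by Ley [10] in general. Gwóźdź [8] showed that it fails for a specially constructed Lipschitz cost on a Cantor group.

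For the distance in dimension $d\ge2$, the best result is due to Nutz and Zhong [14]; see also Aryan and Ghosal [1]. Nutz and Zhong prove selection and expand the cost for **Lipschitz densities with compact, disjoint supports**. In that setting they discovered the kernel in (1.1) and the constant given by (1.2). Their hypotheses exclude, for instance, any two Gaussians. For general marginals, the bound on the excess transport cost that follows from [4, 7] is $O(\varepsilon\log(1/\varepsilon))$. Malamut and Sylvestre [11] removed the logarithm for the quadratic cost.

### Results

Let $d\ge2$ and $m=d-1$. Except in Theorem 4, we assume only that $\mu=f\,dx$ and $\nu=g\,dx$ satisfy
$$
\int |x|(f+g)\,dx<\infty,\qquad \int (f\log_+f+g\log_+g)\,dx<\infty. \tag{H}
$$

Fix a 1-Lipschitz function $u$ with $\int u\,d(\mu-\nu)=W_1$, and put
$$
D(x,y)=|x-y|-u(x)+u(y)\ge0 .
$$
A coupling is optimal exactly when it is concentrated on $\{D=0\}$. A *ray* is a maximal nondegenerate segment, possibly unbounded, along which $u$ decreases at unit rate. We parametrize it by arclength in that direction.

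On the union of the rays, $\mu$ and $\nu$ disintegrate over a common measure on the set of rays. Write $f_\xi(s),g_\xi(s)$ for their densities on the ray $\xi$. The flux
$$
F_\xi(r)=\int_{-\infty}^r(f_\xi-g_\xi)\,ds
$$
is nonnegative. We call the components of $\{F_\xi>0\}$ *active segments*. Section 3 gives the details.

**Theorem 1 (selection).** *Assume (H). On almost every active segment, the restrictions of $f_\xi$ and $g_\xi$ have a unique coupling with a density of the form*
$$
\gamma_\xi(s,t)=A(s)B(t)\,(t-s)_+^{(d-1)/2}f_\xi(s)g_\xi(t),\qquad 0<A,B<\infty. \tag{1.1}
$$
*Let $\gamma$ be the plan that uses these couplings on the active segments and leaves all other mass in place. Then $\pi_\varepsilon\to\gamma$ weakly as $\varepsilon\to0$.*

**Theorem 2 (sharp rate).** *Assume (H), and let $\mathcal H=\int\log_+(f\vee|x|)\,d\mu+\int\log_+(g\vee|y|)\,d\nu$. For $0<\varepsilon\le1$,*
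$$
0\le\int|x-y|\,d\pi_\varepsilon-W_1\le C_d(1+\mathcal H)\,\varepsilon .
$$

For points $x,y$ with coordinates $s<t$ on an active segment, define, $\gamma$-almost everywhere,
$$
\Lambda(x,y)=\log\frac{\gamma_\xi(s,t)}{\sqrt{f_\xi(s)g_\xi(t)}}-\frac12\log\big(f(x)g(y)\big)-\frac{d-1}2\log\big(2\pi|x-y|\big). \tag{1.2}
$$

**Theorem 3 (difference of the costs).** *Assume (H). Then*
$$
G_\varepsilon=\frac{\mathrm{EOT}_\varepsilon-W_1}{\varepsilon}-\frac{d-1}2\log\frac1\varepsilon
$$
*has a limit in $(-\infty,+\infty]$. The limit is finite if and only if some optimal plan $\pi$ satisfies $\int\log|x-y|\,d\pi>-\infty$. In that case $\gamma$ is such a plan, $\Lambda\in L^1(\gamma)$, and $G_\varepsilon\to\int\Lambda\,d\gamma$.*

For example, the limit is finite whenever $\nu$ is a nonzero translate of $\mu$.

**Theorem 4 (failure for singular marginals).** *There are atomless probability measures on $\mathbb R^2$, with compact disjoint supports, for which $\pi_\varepsilon$ does not converge.*

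Theorems 1 and 3 come from a local limit theorem, Theorem 5. It shows that the fluctuations of $\pi_\varepsilon$ across the active segments are asymptotically Gaussian in total variation. We do not settle the case of absolutely continuous marginals with infinite entropy.

### Method

When the supports overlap, arbitrarily short jumps occur and $G_\varepsilon$ may diverge. The variational limit used in [14] then selects nothing, so we work directly with the Schrödinger potentials.

A multiscale exchange argument proves Theorem 2. This confines $\pi_\varepsilon$ to tubes of width $\sqrt\varepsilon$ around the rays. Positivity of the flux gives a Harnack inequality in these tubes, and a monotonicity argument shows that the potentials are asymptotically affine across them. We need not identify the slope: the transverse covariance is additive along a ray, so the slope is absorbed into $A$ and $B$.

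## 2. Estimates uniform in $\varepsilon$

In this section $0<\varepsilon\le1$, and $c,C>0$ depend only on $d$.

### 2.1 Potentials

Since the cost is in $L^1(\mu\otimes\nu)$, the minimizer is unique and has a Lebesgue density of the form $\pi_\varepsilon(x,y)=a(x)b(y)e^{-|x-y|/\varepsilon}$ [13, §4]. Put
$$
h(x)=\int e^{-|x-y|/\varepsilon}b(y)\,dy,\qquad \hat h(y)=\int e^{-|x-y|/\varepsilon}a(x)\,dx .
$$
These functions are positive and finite, and $\varepsilon\log h$ and $\varepsilon\log\hat h$ are 1-Lipschitz. We take the versions $a=f/h$ and $b=g/\hat h$. Suppressing the dependence on $\varepsilon$, define
$$
\alpha=-\log h-\frac u\varepsilon+\frac m2\log\varepsilon,\qquad \beta=\log\hat h-\frac u\varepsilon,
$$
$$
E(x,z,y)=|x-z|+|z-y|-|x-y|=D(x,z)+D(z,y)-D(x,y).
$$
The definitions give, for all $x,y,z$,
$$
\pi_\varepsilon(x,y)=\varepsilon^{-m/2}f(x)g(y)\,e^{\alpha(x)-\beta(y)-D(x,y)/\varepsilon}, \tag{2.1}
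$$
$$
\theta(x)-\theta(y)\le D(x,y)/\varepsilon\qquad\text{for }\theta\in\{\alpha,\beta\}, \tag{2.2}
$$
$$
\varepsilon^{m/2}e^{\beta(z)-\alpha(z)}=h(z)\hat h(z)=\int e^{-E(x',z,y')/\varepsilon}\,d\pi_\varepsilon(x',y'), \tag{2.3}
$$
$$
\int e^{\alpha(x')-\beta(y)-D(x',y)/\varepsilon}\,d\mu(x')=\varepsilon^{m/2}. \tag{2.4}
$$

For $M\ge2$ let $\Gamma_M=\{(x,y):f(x),g(y),|x|,|y|\le M\}$. Every coupling gives $\Gamma_M^c$ mass at most
$$
\Theta(M)=\mu(f\vee|x|>M)+\nu(g\vee|y|>M),
$$
and $\int_2^\infty\Theta(M)\,dM/M\le\mathcal H<\infty$.

### 2.2 Cells

For integers $j\ge0$ put
$$
\ell_j=2^j\varepsilon,\qquad\omega_j=2^{-j/2},\qquad r_j=\omega_j\ell_j=\sqrt{\varepsilon\ell_j},\qquad V_j=\ell_jr_j^m=\varepsilon^{m/2}\ell_j^{(d+1)/2}.
$$
Choose a maximal $\omega_j$-separated set of unit vectors. For each vector $\mathbf e$ in it, tile $\mathbb R^d$ by boxes with one side $\ell_j/(10d)$ parallel to $\mathbf e$ and all other sides $r_j/(10d)$. Give each pair $(x,y)$, measurably, a label $(j,\mathbf e,Q)$ as follows.

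- The scale is $j=0$ if $|x-y|<2\varepsilon$. Otherwise $\ell_j\le|x-y|<2\ell_j$.
- The vector $\mathbf e$ is within $\omega_j$ of the direction of $y-x$. It is arbitrary if $x=y$.
- The box $Q$ belongs to the tiling for $(j,\mathbf e)$ and contains $(x+y)/2$.

A *cell* $\mathcal C$ is the set of pairs with a given label. We write $V_{\mathcal C}=V_j$.

Let $(x,y)\in\mathcal C=(j,\mathbf e,Q)$ and $z\in Q$. The vectors $z-x$ and $y-z$ have length at most $2\ell_j$, and their components orthogonal to $\mathbf e$ are at most $Cr_j$. If $j\ge1$, their components along $\mathbf e$ are at least $\ell_j/4$. Hence $x$ and $y$ lie in a dilate $Q^*$ of $Q$ with $|Q^*|\le CV_j$, and
$$
|z-x|\le \mathbf e\cdot(z-x)+C\varepsilon,\qquad |y-z|\le \mathbf e\cdot(y-z)+C\varepsilon. \tag{2.5}
$$

If also $(x',y')\in(j',\mathbf e',Q')$ and $z\in Q\cap Q'$, then
$$
|x-y|+|x'-y'|-|x-y'|-|x'-y|\ \ge\ c\varepsilon\,\mathbf 1_{j=j'}\frac{|\mathbf e-\mathbf e'|^2}{\omega_j^2}-C\varepsilon. \tag{2.6}
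$$
Indeed, the left side equals $E(x,z,y')+E(x',z,y)-E(x,z,y)-E(x',z,y')$, and the two subtracted terms are at most $C\varepsilon$ by (2.5). This suffices unless $j=j'\ge1$. In that case the directions $n_1,n_2$ of $z-x$ and $y'-z$ are within $C\omega_j$ of $\mathbf e,\mathbf e'$, and
$$
E(x,z,y')=\frac{|z-x|\,|y'-z|\,|n_1-n_2|^2}{|z-x|+|y'-z|+|y'-x|}\ge c\ell_j|n_1-n_2|^2 .
$$
Since $\ell_j=\varepsilon/\omega_j^2$, (2.6) follows.

The next lemma says that near each point the plan uses essentially one scale and one direction.

**Lemma 2.1.** *Let $\rho_{\mathcal C}=\pi_\varepsilon(\mathcal C\cap\Gamma_M)/V_{\mathcal C}$. Then $\sum_{\mathcal C}V_{\mathcal C}\,\rho_{\mathcal C}^{1/2}\le CM^{d+1/2}$.*

*Proof.* Take two cells whose boxes meet, with $j\le j'$. We use the product form of the density, called cyclical invariance in [2]. With (2.6) it gives
$$
\pi_\varepsilon(x,y)\pi_\varepsilon(x',y')\le C\exp\!\big(-c\mathbf 1_{j=j'}|\mathbf e-\mathbf e'|^2/\omega_j^2\big)\,\pi_\varepsilon(x,y')\pi_\varepsilon(x',y).
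$$
Integrate over $(\mathcal C\cap\Gamma_M)\times(\mathcal C'\cap\Gamma_M)$. On the right, let $x',y'$ range over all of $\mathbb R^d$. The integral of the last two factors is then at most
$$
\mu(Q^*\cap\{f\le M\})\,\nu(Q^*\cap\{g\le M\})\le CM^2V_j^2.
$$
Since $V_j/V_{j'}\le2^{-|j-j'|}$,
$$
\rho_{\mathcal C}\rho_{\mathcal C'}\le CM^2\,2^{-|j-j'|}\exp\!\big(-c\mathbf 1_{j=j'}|\mathbf e-\mathbf e'|^2/\omega_j^2\big).
$$

Only finitely many cells meet $\Gamma_M$, and their boxes lie in the ball of radius $2M$. Fix $z$. For each $(j,\mathbf e)$ exactly one box contains $z$; write $\rho_{j,\mathbf e}$ for the corresponding value. Let $(j_*,\mathbf e_*)$ maximize this value overall, and let $\mathbf e_j$ maximize it at scale $j$. Then
$$
\rho_{j,\mathbf e}^4\le(\rho_{j,\mathbf e}\rho_{j_*,\mathbf e_*})(\rho_{j,\mathbf e}\rho_{j,\mathbf e_j})\le CM^4\,2^{-|j-j_*|}\exp\!\big(-c|\mathbf e-\mathbf e_j|^2/\omega_j^2\big).
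$$
The directions at scale $j$ are $\omega_j$-separated, so $\sum_{j,\mathbf e}\rho_{j,\mathbf e}^{1/2}\le CM^{1/2}$. Integrate over $|z|\le2M$. ∎

For a cell with direction $\mathbf e$, write $x'\prec x$ if $|x-x'|\le\mathbf e\cdot(x-x')+\varepsilon$.

**Lemma 2.2.** *Let $\kappa$ be a measure on a cell $\mathcal C$ whose first marginal has density at most $M$, and let $0<\eta\le1$. For all $(x,y)\in\mathcal C$ outside a set of $\kappa$-measure $CM\eta V_{\mathcal C}$, both $\kappa\{(x',y'):x'\prec x\}$ and $\kappa\{(x',y'):x\prec x'\}$ are at least $\eta^dV_{\mathcal C}$.*

*Proof.* Cut $Q^*$ into at most $C\eta^{-m}$ columns parallel to $\mathbf e$, with cross-sections of diameter at most $\eta r_j$. Measure mass with the first marginal of $\kappa$.

Discard the columns of mass at most $2\eta^dV_j$. From every other column, discard an initial and a final piece, each of mass $\eta^dV_j$. Also discard the two adjacent pieces of length $\eta\ell_j$, each of which has mass at most $M\eta^dV_j$. The total discarded mass is at most $CM\eta V_j$.

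If $x$ remains and $x'$ is in the initial piece of its column, then
$$
|x-x'|-\mathbf e\cdot(x-x')\le\frac{(\eta r_j)^2}{2\eta\ell_j}\le\varepsilon .
$$
The final piece is treated in the same way. ∎

### 2.3 Tail bounds

Put $Z_\varepsilon(x,y)=\alpha(x)-\beta(y)$. Put also $\hat u=\varepsilon\log\hat h$ and
$$
R(x,y)=\varepsilon^{-1}\big(|x-y|-\hat u(x)+\hat u(y)\big)\ge0 .
$$

**Proposition 2.3.** *Outside a set of $\pi_\varepsilon$-measure $C/M$, all pairs in $\Gamma_M$ satisfy*
$$
R\le C\log M,\qquad Z_\varepsilon+\tfrac{d+1}2\log(|x-y|\vee\varepsilon)\ge-C\log M .
$$

*Proof.* Let $\tau=M^{-2d-3}$. By Lemma 2.1, the cells with $\rho_{\mathcal C}<\tau$ carry mass at most $C\tau^{1/2}M^{d+1/2}=C/M$ in $\Gamma_M$. Discard them. The other cells satisfy $\sum V_{\mathcal C}\le1/\tau$.

In each remaining cell, discard the pairs with $\pi_\varepsilon(x,y)<\tau^2/V_{\mathcal C}$. Since $\mathcal C\subset Q^*\times Q^*$, their mass is at most $C\tau^2V_{\mathcal C}$. Discard also the exceptional set of Lemma 2.2 for $\kappa=\pi_\varepsilon|_{\mathcal C\cap\Gamma_M}$ and $\eta=\tau^2$. Summed over the cells, these two losses are at most $CM\tau\le C/M$.

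Let $(x,y)\in\mathcal C\cap\Gamma_M$ remain. If $(x',y')\in\mathcal C$ and $x'\prec x$, then $E(x',x,y')\le C\varepsilon$, because (2.5) gives $|y'-x|\le\mathbf e\cdot(y'-x)+C\varepsilon$. By (2.3), $h(x)\hat h(x)\ge c\tau^{2d}V_{\mathcal C}$. Therefore
$$
e^{-R(x,y)}=\frac{\pi_\varepsilon(x,y)\,h(x)\hat h(x)}{f(x)g(y)}\ge c\,\tau^{2d+2}M^{-2}.
$$
Finally, (2.1) gives $e^{Z_\varepsilon}\ge\tau^2M^{-2}\ell_j^{-(d+1)/2}$, and $\ell_j\le|x-y|\vee\varepsilon$. ∎

**Proof of Theorem 2.** For $M\ge2$ we have $\pi_\varepsilon(R>C\log M)\le C/M+\Theta(M)$. Integration against $dM/M$ gives $\int R\,d\pi_\varepsilon\le C(1+\mathcal H)$. Since $\hat u$ is 1-Lipschitz,
$$
\int|x-y|\,d\pi_\varepsilon=\int\hat u\,d(\mu-\nu)+\varepsilon\int R\,d\pi_\varepsilon\le W_1+C(1+\mathcal H)\varepsilon.\qquad∎
$$

The next bound is needed only for Theorem 3.

**Proposition 2.4.** *Let $\pi$ be an optimal plan. Outside a set of $\pi$-measure $C/M$, all pairs in $\Gamma_M$ with $|x-y|\ge1/M$ satisfy $Z_\varepsilon\le C\log M$.*

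*Proof.* Consider the cells that meet $\Gamma'=\Gamma_M\cap\{D=0,\ |x-y|\ge1/M\}$. They have $1/(2M)\le\ell_j\le2M$, so at most $C\log M$ scales occur.

For two pairs in $\{D=0\}$, the left side of (2.6) is nonpositive. At each scale, therefore, every point lies in at most $C$ of the boxes. Hence $\sum V_{\mathcal C}\le CM^d\log M$.

Apply Lemma 2.2 to each $\pi|_{\mathcal C\cap\Gamma'}$ with $\eta=M^{-d-3}$. This discards mass at most $C/M$. Let $(x,y)\in\mathcal C\cap\Gamma'$ remain. If $(x',y')\in\mathcal C$ and $x\prec x'$, then (2.5) gives $D(x,x')+D(x',y)=E(x,x',y)\le C\varepsilon$. By (2.4) and (2.2),
$$
\varepsilon^{m/2}\ge e^{Z_\varepsilon(x,y)}\int e^{-(D(x,x')+D(x',y))/\varepsilon}d\mu(x')\ge c\,e^{Z_\varepsilon(x,y)}\eta^d\varepsilon^{m/2}(2M)^{-(d+1)/2}.\qquad∎
$$

## 3. Coordinates along the rays

The decomposition into rays is classical; see [3]. A second-order analysis across the rays appears in [14]. We derive the form we need.

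Let $T_r$ be the closed set of points $z$ for which some unit vector $n$ satisfies $u(z\pm rn)=u(z)\mp r$. The sets $T_r$, $r>0$, exhaust the relative interiors of the rays. Comparing $u(z+v)$ with $u(z\pm rn)$ gives
$$
|u(z+v)-u(z)+n\cdot v|\le|v|^2/(2r)\qquad(z\in T_r,\ v\in\mathbb R^d).
$$
Thus $n=-\nabla u(z)$, and $z$ lies on only one ray. Applying the inequality at two points shows that $n$ is Lipschitz on $T_r$.

By Whitney's extension theorem [16, Ch. VI], on each compact part of $T_r$ the function $u$ and its gradient agree with those of a $C^{1,1}$ function. Every ray meets $T_r\cap\{u=u_0\}$ for some rationals $r,u_0$. The implicit function theorem therefore splits the rays into countably many disjoint families, each described by:

- a $C^{1,1}$ graph parametrization $\sigma$ of a hypersurface, defined on a ball in $\mathbb R^m$, with Lipschitz unit normal $n(\xi)$;
- a Borel subset $K$ of that ball, and open intervals $\tilde I_\xi\ni0$ for $\xi\in K$.

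The open rays of the family are $\Psi(\xi,\tilde I_\xi)$, where
$$
\Psi(\xi,s)=\sigma(\xi)+s\,n(\xi),\qquad u(\Psi(\xi,s))=u_0-s .
$$
The map $\Psi$ is locally Lipschitz. It is injective on the Borel set $\{\xi\in K,\ s\in\tilde I_\xi\}$. The endpoints of the rays lie in the image of the null set $\{s\in\partial\tilde I_\xi\}$, so they form a null set.

From now on constants may depend on the family.

**Lemma 3.1.** *Let $x=\Psi(\xi,s)$ and $y=\Psi(\xi',t)$ lie on open rays of one family, with $|s|,|t|\le M$.*

(a) *If $s<t$, then $D(x,y)\le C_M|\xi'-\xi|^2/(t-s)$. If $s>t$, then $D(x,y)\ge s-t$.*

(b) *If $x,y\in T_{1/M}$, then $|\xi'-\xi|^2\le C_MD(x,y)$.*

(c) *For almost every $\xi\in K$, the Jacobian $J_\xi(s)$ of $\Psi$ is positive on $\tilde I_\xi$, and there are symmetric matrices $P_\xi(s)$ with the following properties. For $s<t$, the matrix $\Sigma=\Sigma_\xi(s,t)=P_\xi(t)-P_\xi(s)$ is positive definite,*
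$$
\det\Sigma=\frac{(t-s)^m}{J_\xi(s)J_\xi(t)},
$$
*and, as $\xi'\to\xi$,*
$$
D(x,y)=\tfrac12(\xi'-\xi)^T\Sigma^{-1}(\xi'-\xi)+o(|\xi'-\xi|^2).
$$

*Proof.* Write $n=n(\xi)$ and $n'=n(\xi')$, and let $\Delta$ denote an increment from $\xi$ to $\xi'$. We have $D(x,y)=|y-x|-(t-s)$ and
$$
|y-x|^2-(t-s)^2=(\Delta\sigma+s\Delta n)\cdot(\Delta\sigma+t\Delta n)+(t-s)\,\Delta\sigma\cdot(n+n'). \tag{3.1}
$$
With $\xi_\vartheta=\xi+\vartheta\Delta\xi$, normality of $n$ gives
$$
\Delta\sigma\cdot(n+n')=\int_0^1\big(n+n'-2n(\xi_\vartheta)\big)\cdot \nabla\sigma(\xi_\vartheta)\Delta\xi\;d\vartheta .
$$
This is always $O(|\Delta\xi|^2)$, which proves (a). It is $o(|\Delta\xi|^2)$ if $n$ is differentiable at $\xi$, since $\int_0^1(1-2\vartheta)\,d\vartheta=0$.

For (c), view $\nabla\sigma$ as an isomorphism $\mathbb R^m\to n^\perp$. At almost every $\xi$ we have $\nabla n=W\nabla\sigma$, where the shape operator $W$ is symmetric on $n^\perp$.

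For $t=0$, the left side of (3.1) is nonnegative for all $\xi'\in K$ and $s\in\tilde I_\xi$, because $u$ is 1-Lipschitz. At a density point of $K$ this gives $\mathrm{Id}+sW\ge0$ on $\tilde I_\xi$. The interval is open and contains $0$, so $\mathrm{Id}+sW>0$ there. Now (c) follows from (3.1), with
$$
J_\xi(s)=|\det \nabla\sigma|\det(\mathrm{Id}+sW),\qquad P_\xi(s)=(\nabla\sigma)^{-1}\,s(\mathrm{Id}+sW)^{-1}(\nabla\sigma)^{-T},
$$
because
$$
t(\mathrm{Id}+tW)^{-1}-s(\mathrm{Id}+sW)^{-1}=(t-s)(\mathrm{Id}+sW)^{-1}(\mathrm{Id}+tW)^{-1}.
$$

For (b), let $r=1/M$, $x^-=x-rn$ and $y^+=y+rn'$. Choose a unit vector $\mathbf e$ with $\mathbf e\cdot(y^+-x^-)=|y^+-x^-|$. This length is at least $u(x)-u(y)+2r$, so
$$
D(x,y)\ge\big(|y-x|-\mathbf e\cdot(y-x)\big)+r(1-\mathbf e\cdot n)+r(1-\mathbf e\cdot n').
$$
All three terms are nonnegative, and $D\le C_M$. Hence $n-\mathbf e$, $n'-\mathbf e$ and $y-x-|y-x|\mathbf e$ are $O(\sqrt D)$. It follows that $\Delta\sigma=y-x-tn'+sn=D\mathbf e+O(\sqrt D)$. Finally, $|\Delta\xi|\le|\Delta\sigma|$. ∎

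By the area formula, the densities along the rays are $f_\xi(s)=f(\Psi(\xi,s))J_\xi(s)$ and $g_\xi(s)=g(\Psi(\xi,s))J_\xi(s)$.

Under an optimal plan, almost surely either $x=y$, or $x$ and $y$ lie on one open ray with $s<t$. Disintegration in $\xi$ gives couplings of $f_\xi$ and $g_\xi$ under which $F_\xi(r)$ is the mass of $\{s<r<t\}$. Thus $F_\xi\ge0$, and $F_\xi>0$ on $(s,t)$ whenever $(s,t)$ is in the support. On each ray the active segments have only countably many endpoints. We conclude:

> **(O)** Under any optimal plan, almost surely either $x$ and $y$ lie in the same active segment, or $x=y$ and this point lies in no active segment.

Label each active interval by the first rational number it contains, in a fixed enumeration. Up to a null set, this splits the union of the active segments into countably many Borel *bundles*
$$
\mathcal B=\Psi(\Omega),\qquad\Omega=\{(\xi,s):\xi\in K,\ s\in I_\xi\}.
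$$
Here $K$ is bounded and $I_\xi$ is a single active interval. When working in a bundle we set $f_\xi=g_\xi=0$ off $\Omega$. This does not change $F_\xi$ on $I_\xi$.

We use two facts about weak limits. First, $\Pi(\mu,\nu)$ is compact, and every cluster point of $\pi_\varepsilon$ is optimal by Theorem 2. Second, weak convergence in $\Pi(\mu,\nu)$ is preserved by restriction to any product of Borel sets. To see this, approximate the two indicators by bounded continuous functions in $L^1(\mu)$ and $L^1(\nu)$.

## 4. The local limit theorem

Fix a bundle, put $\delta=\sqrt\varepsilon$, and let $(X,Y)\sim\pi_\varepsilon$. On the event $\{X,Y\in\mathcal B\}$ write
$$
X=\Psi(\xi,s),\qquad Y=\Psi(\xi+\delta w,t).
$$
Regard $\alpha$ and $\beta$ as functions on $\Omega$. By (2.1), the variables $(\xi,s,t,w)$ have the sub-probability density
$$
p_\varepsilon=f_\xi(s)\,g_{\xi+\delta w}(t)\exp\big(\alpha(\xi,s)-\beta(\xi+\delta w,t)-D(X,Y)/\varepsilon\big). \tag{4.1}
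$$
For $s<t$ and $\lambda\in\mathbb R^m$, let $\phi_\lambda$ be the Gaussian density in $w$ with mean $\Sigma\lambda$ and covariance $\Sigma=\Sigma_\xi(s,t)$.

**Theorem 5.** *For almost every $\xi\in K$ the coupling (1.1) exists and is unique, and it is measurable in $\xi$. There are measurable maps $\lambda_\varepsilon:K\to\mathbb R^m$, bounded in measure as $\varepsilon\to0$, such that*
$$
\|p_\varepsilon-\gamma_\xi\,\phi_{\lambda_\varepsilon(\xi)}\|_{L^1(d\xi\, ds\, dt\, dw)}\to0,
$$
*and*
$$
\alpha(\xi,s)-\beta(\xi,t)-\Lambda+\tfrac12\lambda_\varepsilon^T\Sigma\lambda_\varepsilon\to0
$$
*in measure with respect to $\gamma_\xi(s,t)\,d\xi\,ds\,dt$.*

In the proof, for functions, $o(1)$ and $O(1)$ mean convergence to zero and boundedness *in Lebesgue measure on bounded sets*, as $\varepsilon\to0$. A function may be undefined on a set whose measure tends to zero locally. Both notions are preserved by the shifts $\xi\mapsto\xi+\delta v$. Such a shift changes any fixed measurable function, including $\mathbf 1_\Omega$, by $o(1)$. Tightness and uniform integrability are meant along arbitrary sequences $\varepsilon\to0$.

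### Step 1. Tightness

By (O) and the two facts about weak limits, the probability that exactly one of $X,Y$ lies in $\mathcal B$ tends to zero. Under $p_\varepsilon$, the densities of $(\xi,s)$ and of $(\xi+\delta w,t)$ are dominated by $f_\xi(s)$ and $g_\xi(t)$ respectively. They therefore converge to these functions in $L^1$.

Theorem 2 bounds $\int D\,d\pi_\varepsilon/\varepsilon$. By Lemma 3.1(b), $w$ is tight, and hence so is $p_\varepsilon$. Define
$$
\mathcal G_M=\{X,Y\in\mathcal B;\ |s|,|t|,|w|\le M;\ \alpha(X)-\beta(Y)\ge-M\}.
$$
Using Proposition 2.3 for the last condition, we obtain
$$
\lim_{M\to\infty}\limsup_{\varepsilon\to0}\pi_\varepsilon(\{X\in\mathcal B\}\setminus\mathcal G_M)=0. \tag{4.2}
$$

### Step 2. A Harnack inequality

Fix $L\ge1$ and a compact interval $I$. For $\xi_0$ with $I\subset I_{\xi_0}$, consider the tube
$$
\{(\xi,s)\in\Omega:|\xi-\xi_0|<L\delta,\ s\in I\}.
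$$
Let $\mathrm{osc}_\varepsilon(\xi_0;I,L)$ be the diameter of the set of all values taken by $\alpha$ or $\beta$ on this tube. We claim that
$$
\mathrm{osc}_\varepsilon(\,\cdot\,;I,L)=O(1)\quad\text{on }\{\xi_0\in K:I\subset I_{\xi_0}\}. \tag{4.3}
$$

Call rationals $s_-<s_0<s_1<s_+$ and $\eta>0$ *admissible* for $\xi_0$ if $[s_-,s_+]\subset I_{\xi_0}$ and
$$
\int_{-\infty}^{s_-}f_{\xi_0}-\int_{-\infty}^{s_+}g_{\xi_0}\ge\eta. \tag{4.4}
$$
Since $F_{\xi_0}>0$ on $I$, finitely many admissible intervals $(s_0,s_1)$ cover $I$. There are countably many finite lists of such data, and oscillation is subadditive over overlapping intervals. It therefore suffices to treat $I=[s_0,s_1]$ on the set $K'$ where one fixed choice of data is admissible.

Fix $\zeta>0$. Choose $M$ so that the limsup in (4.2) is below $\zeta$, and then $L'$ with $(1+M/L')^m\le1+\zeta$. Let $B_1,B_2$ be the balls about $\xi_0$ of radii $L'\delta$ and $(L'+M)\delta$. Put
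$$
\mathcal E_{\xi_0}=\mathcal G_M\cap\{\xi\in B_1,\ s<s_-,\ t\ge s_+\}.
$$
Conservation of mass gives
$$
\pi_\varepsilon(\mathcal E_{\xi_0})\ge\int_{B_1}\!\int_{-\infty}^{s_-}f_\xi-\int_{B_2}\!\int_{-\infty}^{s_+}g_\xi-\pi_\varepsilon(\{X\in\mathcal B,\ \xi\in B_1\}\setminus\mathcal G_M).
$$
Divide by $|B_1|$. By Fubini's theorem and the $L^1$ convergence of ball averages, the right side then differs from the left side of (4.4) by at most $2\zeta+o(1)$ in $L^1(d\xi_0)$. Hence
$$
\pi_\varepsilon(\mathcal E_{\xi_0})\ge\eta|B_1|/2
$$
for all $\xi_0\in K'$ outside a set of measure $4\zeta/\eta+o(1)$.

Take such a $\xi_0$, a pair $(x,y)\in\mathcal E_{\xi_0}$, and points $z,z'$ of the tube. By Lemma 3.1(a), $D(x,z)$ and $D(z,y)$ are at most $C'\varepsilon$, with $C'$ independent of $\xi_0$ and $\varepsilon$. The same holds for $z'$. Since $|B_1|$ is a constant times $\varepsilon^{m/2}$, (2.3) gives
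$$
\alpha(z)\le\beta(z)+C''.
$$
In the other direction, (2.2) gives
$$
\beta(z)\le\beta(y)+C'\le\alpha(x)+M+C'\le\alpha(z')+M+2C'.
$$
These two inequalities bound the oscillation. Since $\zeta$ is arbitrary, (4.3) follows.

### Step 3. Uniform integrability

By (2.2),
$$
p_\varepsilon\le f_\xi(s)\,g_{\xi+\delta w}(t)\,e^{\alpha(\xi,s)-\beta(\xi,s)}.
$$
Each factor is tight under $p_\varepsilon$, by (4.3) and the domination of the marginals. Thus the mass of $\{p_\varepsilon>M\}$ is uniformly small for large $M$, so $p_\varepsilon$ is uniformly integrable.

Put $q=\frac12w^T\Sigma^{-1}w$ for $s<t$ in $I_\xi$, and $q=+\infty$ otherwise. By (4.1), (4.3) and Lemma 3.1(a),(c),
$$
p_\varepsilon=f_\xi(s)g_\xi(t)\,e^{\alpha(\xi,s)-\beta(\xi+\delta w,t)-q}+o(1). \tag{4.5}
$$
In particular $\log p_\varepsilon=O(1)$ on $\mathcal S=\{s<t,\ f_\xi(s)g_\xi(t)>0\}$.

### Step 4. Invariance under transverse shifts

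For $v\in\mathbb R^m$, let $\tau_v$ replace $\xi$ by $\xi+\delta v$. Put
$$
\alpha^v=(\tau_v\alpha-\alpha)(\xi,s),\qquad\beta^v=(\tau_v\beta-\beta)(\xi+\delta w,t),
$$
with value $0$ where undefined. Both are $O(1)$ by (4.3). By (4.5),
$$
\tau_vp_\varepsilon=p_\varepsilon e^{\alpha^v-\beta^v}+o(1).
$$

The marginals of $\tau_vp_\varepsilon-p_\varepsilon$ in $(\xi,s)$ and in $(\xi+\delta w,t)$ tend to zero in $L^1$, by Step 1. Therefore
$$
\int(\tau_vp_\varepsilon-p_\varepsilon)(\tanh\alpha^v-\tanh\beta^v)\to0 .
$$
The integrand is tight and uniformly integrable. Up to $o(1)$ it equals
$$
p_\varepsilon\,(e^{\alpha^v-\beta^v}-1)(\tanh\alpha^v-\tanh\beta^v)\ge0 .
$$
So its negative part tends to zero in $L^1$, and hence so does the whole integrand. Since $\log p_\varepsilon$, $\alpha^v$ and $\beta^v$ are $O(1)$ on $\mathcal S$, we get
$$
\alpha^v-\beta^v=o(1)\ \text{ on }\mathcal S,\qquad\|\tau_vp_\varepsilon-p_\varepsilon\|_1\to0. \tag{4.6}
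$$
By dominated convergence, the first statement also holds with $v$ as an additional variable.

We deduce that the second marginal constraint holds ray by ray. Let $\tilde p_\varepsilon(\xi,s,t,w)=p_\varepsilon(\xi-\delta w,s,t,w)$, and let $p_\varepsilon^L$ be the average of $\tau_vp_\varepsilon$ over $|v|<L$. Then
$$
\|\tilde p_\varepsilon-p_\varepsilon\|_1\le2\|p_\varepsilon^L-p_\varepsilon\|_1+C\int\min(1,|w|/L)\,p_\varepsilon .
$$
Letting $\varepsilon\to0$ and then $L\to\infty$ shows that the left side tends to zero. With Step 1 this gives, in $L^1(\mathbb R^m\times\mathbb R)$,
$$
\int p_\varepsilon\,dt\,dw\to f_\xi(s),\qquad\int p_\varepsilon\,ds\,dw\to g_\xi(t). \tag{4.7}
$$

### Step 5. The limit on a single ray

There is at most one coupling of the form (1.1). Indeed, two of them satisfy $\gamma'_\xi=e^{\varphi(s)-\psi(t)}\gamma_\xi$ with finite $\varphi,\psi$. The nonnegative function $(\gamma'_\xi-\gamma_\xi)(\tanh\varphi(s)-\tanh\psi(t))$ has integral zero, because the marginals agree. So $\gamma_\xi'=\gamma_\xi$.

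**Claim.** *Every sequence $\varepsilon\to0$ has a subsequence $\varepsilon_k$ with the following property. For each $\eta>0$ there are measurable sets $K_k\subset K$ with $|K\setminus K_k|<\eta$ such that, if $\xi\in K_k$ for all $k$ in an infinite set, then the coupling (1.1) exists for $\xi$. Moreover, along a subsequence of that infinite set and for some $\lambda\in\mathbb R^m$,*
$$
p_{\varepsilon_k}(\xi,\cdot)\to\gamma_\xi\phi_\lambda\ \text{ in }L^1,\qquad\alpha(\xi,s)-\beta(\xi,t)\to\Lambda-\tfrac12\lambda^T\Sigma\lambda\quad\gamma_\xi\text{-a.e.}
$$

*Proof.* Choose the subsequence so that (4.5), the first part of (4.6), and the convergence $\mathbf 1_\Omega(\xi+\delta w,t)\to\mathbf 1_\Omega(\xi,t)$ hold almost everywhere. Arrange also that (4.7) holds in $L^1(\mathbb R)$ for almost every $\xi$. Exclude the exceptional values of $\xi$ from every $K_k$.

By (4.3), we can choose $K_k$ so that each $\mathrm{osc}_{\varepsilon_k}(\xi;I,L)$, for $L\in\mathbb N$ and $I\subset I_\xi$ with rational endpoints, is bounded on $K_k$ independently of $k$. By Steps 1 and 3, the de la Vallée-Poussin criterion and Markov's inequality, we can also make the family $\{p_{\varepsilon_k}(\xi,\cdot):k\ge1,\ \xi\in K_k\}$ tight and uniformly integrable. These countably many requirements can be met with a total loss of measure below $\eta$.

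*Compactness.* Fix $\xi$ as in the claim and a point $s_*\in I_\xi$. Put
$$
\alpha_k(w,s)=\alpha(\xi+\delta_kw,s)-\beta(\xi,s_*),\qquad\beta_k(w,t)=\beta(\xi+\delta_kw,t)-\beta(\xi,s_*),
$$
with value $0$ where undefined. These functions are locally uniformly bounded on $\mathbb R^m\times I_\xi$. Locally, the set where they are undefined has measure tending to zero.

By (2.2), $\alpha_k(0,\cdot)$ and $\beta_k(0,\cdot)$ are nondecreasing. By Helly's theorem they converge pointwise along a subsequence, to $\alpha_0$ and $\beta_0$.

By (2.2) and Lemma 3.1(a), locally and wherever both values are defined,
$$
\beta_k(w,t)-\beta_k(w+v,t+r)\le C|v|^2/r\qquad(r>0). \tag{4.8}
$$
For $|v|\le r$ this gives
$$
|\beta_k(w+v,t+r)-\beta_k(w,t)|\le\beta_k(w+v,t+r)-\beta_k(w,t)+2Cr .
$$
Integrate over a compact box. The difference on the right cancels except in a boundary layer. So the integral of the left side is at most $C'r$, plus a term that tends to zero as $k\to\infty$ uniformly in the shift. Every small shift is a difference of two small shifts with $|v|\le r$. By the Kolmogorov–Riesz theorem, along a subsequence $\beta_k\to\beta_\infty$ in $L^1_{\rm loc}$ and almost everywhere.

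*The limit is affine in $w$.* By (4.6), for almost all $v,w$ and almost all $s<t$ with $f_\xi(s)g_\xi(t)>0$,
$$
\beta_\infty(w+v,t)-\beta_\infty(w,t)=\lim_k\big(\alpha_k(v,s)-\alpha_k(0,s)\big).
$$
Since $F_\xi>0$, any two points of $I_\xi$ are both preceded by a set of positive $f_\xi$-mass. So on $\{g_\xi(t)>0\}$ the left side is almost everywhere a function of $v$ alone. Mollifying in $w$ shows that on this set
$$
\beta_\infty(w,t)=\tilde\beta(t)-\lambda\cdot w,
$$
with $\lambda$ independent of $t$. Passing to the limit in (4.8) gives
$$
\beta_0(t-r)-C|w|^2/r\le\tilde\beta(t)-\lambda\cdot w\le\beta_0(t+r)+C|w|^2/r .
$$
Let $w\to0$ and then $r\to0$. Since $\beta_0$ is monotone, $\tilde\beta=\beta_0$ almost everywhere on $\{g_\xi>0\}$.

*Identification.* By (4.5) and Vitali's theorem,
$$
p_{\varepsilon_k}(\xi,\cdot)\to f_\xi(s)g_\xi(t)\,e^{\alpha_0(s)-\beta_0(t)+\lambda\cdot w-q}\quad\text{in }L^1 .
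$$
By Lemma 3.1(c), this limit equals $\gamma_\xi\phi_\lambda$, where
$$
\gamma_\xi(s,t)=f_\xi(s)g_\xi(t)\,\frac{(2\pi(t-s)_+)^{m/2}}{\sqrt{J_\xi(s)J_\xi(t)}}\exp\Big(\alpha_0(s)-\beta_0(t)+\tfrac12\lambda^T\big(P_\xi(t)-P_\xi(s)\big)\lambda\Big).
$$
Whatever the value of $\lambda$, this has the form (1.1). It has the required marginals by (4.7). Finally, (1.2) can be written as
$$
\Lambda=\log\frac{\gamma_\xi(s,t)}{f_\xi(s)g_\xi(t)}-\frac12\log\det(2\pi\Sigma),
$$
so $\alpha_0(s)-\beta_0(t)=\Lambda-\frac12\lambda^T\Sigma\lambda$. ∎

### Step 6. Conclusion

Let $\bar p_\varepsilon(\xi)=\int p_\varepsilon(\xi,\cdot,\cdot,w)\,dw\in L^1(\mathbb R^2)$. This family is Cauchy in measure on $K$ as $\varepsilon\to0$.

Suppose not. Then there are $\eta>0$ and sequences $\varepsilon_k,\varepsilon_k'\to0$ with $\|\bar p_{\varepsilon_k}(\xi)-\bar p_{\varepsilon'_k}(\xi)\|_1>\eta$ on sets of measure greater than $3\eta$. Apply the claim to both sequences, and intersect these sets with the resulting $K_k$ and $K_k'$. The intersections have measure greater than $\eta$. Since $|K|<\infty$, some $\xi$ lies in infinitely many of them. Along a subsequence, $\bar p_{\varepsilon_k}(\xi)$ and $\bar p_{\varepsilon_k'}(\xi)$ both converge to the unique $\gamma_\xi$, a contradiction.

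Thus $\bar p_\varepsilon$ has a measurable limit in measure. In the claim, the points lying in infinitely many $K_k$ form a set of measure at least $|K|-\eta$. So for almost every $\xi$ the coupling $\gamma_\xi$ exists and equals this limit.

The same argument by contradiction shows that
$$
\inf_{\lambda\in\mathbb Q^m}\Big\{\|p_\varepsilon(\xi,\cdot)-\gamma_\xi\phi_\lambda\|_1+\int1\wedge\big|\alpha(\xi,s)-\beta(\xi,t)-\Lambda+\tfrac12\lambda^T\Sigma\lambda\big|\,d\gamma_\xi\Big\}
$$
tends to zero in measure. Here we use that the expression in braces is continuous in $\lambda$. Choose $\lambda_\varepsilon(\xi)$ measurably, within $\varepsilon$ of the infimum. The expression is at most $3\|f_\xi\|_1$, so its integral over $K$ tends to zero. Tightness of $w$ then shows that $\lambda_\varepsilon$ is bounded in measure. This proves Theorem 5. ∎

**Proof of Theorem 1.** By Theorem 5, and since $\delta w\to0$ in probability, the restriction of $\pi_\varepsilon$ to each $\mathcal B\times\mathcal B$ converges weakly to that of $\gamma$. Any cluster point therefore agrees with $\gamma$ on these sets. It is optimal, so by (O) it leaves all other mass in place. Hence it equals $\gamma$. ∎

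**Remarks.**

1. Theorem 5 and Fatou's lemma give $\liminf\varepsilon^{-1}\int D\,d\pi_\varepsilon\ge\frac{d-1}2\sum_{\mathcal B}\mu(\mathcal B)$. So the order $\varepsilon$ in Theorem 2 is exact whenever $\mu\ne\nu$.
2. The objective of a coupling $\pi$ exceeds $\mathrm{EOT}_\varepsilon$ by $\varepsilon H(\pi\mid\pi_\varepsilon)$. By Pinsker's inequality, all $o(\varepsilon)$-approximate minimizers also converge to $\gamma$.

## 5. Proof of Theorem 3

By (2.1), $G_\varepsilon=\int\alpha\,d\mu-\int\beta\,d\nu$. Hence
$$
G_\varepsilon=\int Z_\varepsilon\,d\pi\qquad\text{for every }\pi\in\Pi(\mu,\nu). \tag{5.1}
$$
We evaluate this under $\pi_\varepsilon$ for a lower bound, and under an optimal plan for an upper bound.

*The dichotomy.* By Proposition 2.3 and the integrability of $\Theta(M)/M$, the negative parts of $Z_\varepsilon+\frac{d+1}2\log(|x-y|\vee\varepsilon)$ are uniformly integrable under $\pi_\varepsilon$. The same then holds for the negative parts of $Z_\varepsilon$. With Theorem 1 we obtain, for every $r>0$,
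$$
\liminf_{\varepsilon\to0}G_\varepsilon\ge-C-\frac{d+1}2\int\log(|x-y|\vee r)\,d\gamma ,
$$
with $C$ independent of $r$. So $G_\varepsilon\to+\infty$ if $\int\log|x-y|\,d\gamma=-\infty$.

Suppose instead that some optimal plan $\pi$ has $\int\log|x-y|\,d\pi>-\infty$. By Proposition 2.4,
$$
\pi(Z_\varepsilon>C\log M)\le C/M+\Theta(M)+\pi(|x-y|<1/M).
$$
The right side does not depend on $\varepsilon$ and is integrable against $dM/M$. So the positive parts of $Z_\varepsilon$ are uniformly integrable under $\pi$, and $G_\varepsilon$ is bounded above. It follows that $\int\log|x-y|\,d\gamma>-\infty$, and we may take $\pi=\gamma$.

*The finite limit.* Now $\gamma$ does not charge the diagonal, so the bundles carry all the mass. On each bundle put $\varsigma_\varepsilon=(\lambda_\varepsilon^T\Sigma\lambda_\varepsilon)^{1/2}$. These variables are tight under $\gamma$. From any sequence $\varepsilon\to0$, extract a subsequence along which $(\Lambda,\varsigma_\varepsilon)$ converges in law under $\gamma$, to a pair that we denote by $(\Lambda,\varsigma)$.

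Under $\gamma$, Theorem 5 shows that $Z_\varepsilon$ converges in law to $\Lambda-\varsigma^2/2$.

Under $\pi_\varepsilon$, comparing (4.5) with Theorem 5 shows that
$$
Z_\varepsilon-\big(\Lambda+\lambda_\varepsilon\cdot w-\varsigma_\varepsilon^2/2\big)\to0
$$
in probability, where $\Lambda$ and $\varsigma_\varepsilon$ are evaluated at $(\xi,s,t)$. Under $\phi_{\lambda_\varepsilon}$, the variable $\lambda_\varepsilon\cdot w$ is Gaussian with mean and variance $\varsigma_\varepsilon^2$. So $Z_\varepsilon$ converges in law to $\Lambda+\varsigma^2/2+\varsigma N$, where $N$ is an independent standard Gaussian.

Apply Fatou's lemma to (5.1) under each of the two couplings, using the two one-sided uniform integrability statements. After integrating out $N$,
$$
-\infty<\mathbb E[\Lambda+\varsigma^2/2]\le\liminf G_\varepsilon\le\limsup G_\varepsilon\le\mathbb E[\Lambda-\varsigma^2/2]<\infty .
$$
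Both random variables are therefore integrable, and $\varsigma=0$ almost surely. Hence $\Lambda\in L^1(\gamma)$ and $G_\varepsilon\to\int\Lambda\,d\gamma$. ∎

The proof also shows that when the limit is finite, Theorem 5 holds with $\lambda_\varepsilon=0$. The Gaussian fluctuations are then centred on the rays.

## 6. Proof of Theorem 4

As in [8], we use widely separated scales. Here they are placed in the marginals, and the cost is the Euclidean distance.

Let $r_i=2^{-i^2}$. Let $\rho$ be the law of $\sum_{i\ge1}b_ir_i$, where the $b_i\in\{0,1\}$ are independent fair bits. On $\mathbb R^2$ take
$$
\mu=\mathrm{Unif}\{0,1\}\otimes\rho,\qquad\nu=\mathrm{Unif}\{2,3\}\otimes\rho .
$$
For $x=(s,\xi)$ and $y=(t,\xi')$ put $\ell=t-s\in\{1,2,3\}$ and
$$
D=|x-y|-\ell=\frac{(\xi-\xi')^2}{\sqrt{\ell^2+(\xi-\xi')^2}+\ell}.
$$

Fix $\kappa>0$ and let $\varepsilon_n=r_n^2/\kappa$. Let $E_n$ be the event that the first $n-1$ bits of $\xi$ and $\xi'$ agree, and let $\chi_n$ be the indicator that their $n$th bits differ. Uniformly on $E_n$,
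$$
D/\varepsilon_n=\kappa\chi_n/(2\ell)+o(1).
$$
Off $E_n$ we have $|\xi-\xi'|\ge r_{n-1}/2$, so $D/\varepsilon_n\ge c_\kappa16^n$.

Put $k(\ell)=\frac12(1+e^{-\kappa/(2\ell)})$. By matrix scaling, choose $A,B>0$ so that the $2\times2$ array $\frac14A(s)B(t)k(t-s)$ has uniform marginals. Define
$$
\gamma_n=2^{n-1}\mathbf 1_{E_n}A(s)B(t)e^{-\kappa\chi_n/(2\ell)}\,\mu\otimes\nu,\qquad Q_n=c_n2^{n-1}A(s)B(t)e^{-D/\varepsilon_n}\,\mu\otimes\nu,
$$
where $c_n$ makes $Q_n$ a probability measure. Then $\gamma_n\in\Pi(\mu,\nu)$. The estimates above give $c_n\to1$ and $H(\gamma_n\mid Q_n)\to0$.

On $\Pi(\mu,\nu)$ the entropic objective equals $\varepsilon_nH(\cdot\mid Q_n)$ plus a constant. Hence $H(\pi_{\varepsilon_n}\mid Q_n)\to0$. By Pinsker's inequality, $\|\pi_{\varepsilon_n}-\gamma_n\|_{TV}\to0$.

The law of $(s,t)$ under $\pi_{\varepsilon_n}$ therefore converges to the array $\frac14A(s)B(t)k(t-s)$. Its cross-ratio is
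$$
\frac{k(2)^2}{k(1)k(3)}=\frac{(1+e^{-\kappa/4})^2}{(1+e^{-\kappa/2})(1+e^{-\kappa/6})}.
$$
This equals $1-(1+o(1))e^{-\kappa/6}$ as $\kappa\to\infty$, so it is not constant in $\kappa$. Two suitable values of $\kappa$ give two sequences $\varepsilon_n\to0$ with different limits. ∎
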